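\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\par\noindent\textbf{#1.} }{\hfill$\Box$\par\medskip}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}

\begin{document}

\title{Global Renormalization Group Flow of the\\
Hierarchical Coulomb Gas for Every Block Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
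We study the exact renormalization group transformation of the
two--dimensional hierarchical Coulomb gas for every block size $L>1$ and every
inverse temperature $\beta>0$. Up to translation, there is exactly one
nontrivial fixed point for each integer $j\ge1$ with $\beta<8\pi/j^2$, and it
has $2j-2$ unstable directions. Every orbit converges. If $\beta<8\pi$, the
fixed points with $j=1$ attract an open dense set, and they attract the
standard, hard--core and Villain gases at every activity. Consequently the
pressure and the fractional charge exponent are real analytic on the whole
interval $0<\beta<8\pi$, so there is no intermediate phase. Earlier results on
this flow required either $\beta$ close to $8\pi$ or the limit $L\downarrow1$.
\end{abstract}

\section{Introduction}

Given real numbers $L>1$ and $\beta>0$, we study the iterates of the map
\begin{equation}\label{R}
Ru=-\ln\left(e^{\tau\partial_x^2}\,e^{-bu}\right),\qquad
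b=L^2,\quad \tau=\frac{\beta}{4\pi}\ln L,
\end{equation}
on continuous $2\pi$--periodic functions modulo constants. We show that its
fixed points are $0$ and the translates of functions $\phi_j$ of least period
$2\pi/j$, one for each $j\ge1$ with $\beta<8\pi/j^2$, and that $R^nu$ converges
to a fixed point for every $u$. For $\beta\ge8\pi$ the limit is $0$. For
$\beta<8\pi$ it is a translate of $\phi_1$ for an open dense set of $u$. No
smallness, parity or sign condition is imposed.

The map (\ref{R}) is the renormalization group (RG) transformation of the
hierarchical Coulomb gas with block size $L$. When $L\downarrow1$ with
$t=n\ln L$ fixed, its iteration formally turns into the equation
\begin{equation}\label{pde}
u_t=\alpha\,(u_{xx}-u_x^2)+2u,\qquad \alpha=\beta/4\pi .
\end{equation}
Guidi and Marchetti \cite{GM} found the even equilibria of (\ref{pde}),
determined their stability, and studied global convergence for even data with
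$u\ge u(0)=0$ and $\alpha u_{xx}<1$. One of their aims was to test the
conjecture of Gallavotti and Nicol\`o \cite{GN} that the Coulomb gas has a phase
transition at each of the values $8\pi(1-1/2n)$. They found no bifurcation from
the stable branch.

Equation (\ref{pde}) is, however, an approximation, since a gas has an integer
number $b\ge2$ of sites per block. Our aim is to settle the question for the
gas itself. We prove that for all $\beta<8\pi$ its flow converges to $\phi_1$,
whatever the activity, and that its pressure and fractional charge exponent are
real analytic in $\beta$ there. The exponent is singular at $8\pi$.

For $L>1$, the low temperature phase was studied in \cite{BGN,MP}. Marchetti
and Perez \cite{MP} and Benfatto and Renn \cite{BR} constructed a locally stable
nontrivial fixed point for $\beta$ slightly below $8\pi$. The strongest results
known to us are those of Biskup and Huang \cite{BH}, whose inverse temperature
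is reciprocal to ours. For activities $\lambda$ that are strictly positive and
positive definite, with $\lambda(q+1)/\lambda(q)$ bounded for $q\ge0$, they
prove convergence of the flow and sharp asymptotics of correlations when
$\beta>8\pi-\varepsilon$. They expect that neither the small $\varepsilon$ nor
the exclusion of the hard--core gas is necessary. We remove both restrictions
for the flow and for the fractional charge. They also treat the field
covariance, the logarithmic corrections at $8\pi$, and a parameter $\tau$ that
varies slightly with the scale; we do not take up these matters. Our results
concern the hierarchical model only. For the Villain gas on $\Z^2$, see
\cite{DL}.

The analysis in \cite{GM} rests on a phase plane and on the monotonicity of a
period function. For $L>1$ the fixed point equation is nonlocal and neither is
available. We use two facts instead. First, $R$ preserves the functions that
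are convex and decreasing in $\cos x$. Second, for such a potential the leading
odd eigenvalue of the linearized map lies strictly above the leading nontrivial
even one (Proposition \ref{order}). At a fixed point the odd eigenvalue equals
$1$ by translation invariance, so stability follows with no small parameter.

Several tools are borrowed. The proof of Proposition \ref{order} combines the
comparison with affine potentials that Lavine \cite{La} used for the spectral
gap with positivity in Fourier space, in the manner of Albert \cite{Al} and
Angulo and Natali \cite{AN}. The reflection argument for the symmetry of fixed
points comes from Chen and Matano \cite{CM}. The Liapunov function is that of
Boyd's power method \cite{Bo}.

Section \ref{model} recalls the model. Section \ref{tools} provides a Liapunov
function, a bound on zeros and two invariant cones. The fixed points are
classified in Section \ref{fixed} (Theorem \ref{classification}). Global
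convergence is proved in Section \ref{stability} (Theorem \ref{global}), where
we also return to (\ref{pde}). The consequences for the gas are Theorems
\ref{universal} and \ref{phase} in Section \ref{gas}.

\section{The Renormalization Group Transformation}\label{model}

Let $\T=\R/2\pi\Z$. We write $\av f$ for the mean of $f$ over $\T$, $\hat f(q)$
for its Fourier coefficients, and $\|f\|_p=\av{|f|^p}^{1/p}$. Put
\[
G=e^{\tau\partial_x^2},\qquad Tf=G(f^b),
\]
so that $e^{-Ru}=Te^{-u}$. The Gaussian convolution $G$ multiplies $e^{ipx}$ by
$e^{-\tau p^2}$ for every real $p$. On $\T$ it is injective and positive
definite, and its kernel is analytic and strictly positive.

Suppose for the moment that $b\ge2$ is an integer. The gas \cite{MP,GM} lives
on a set $\Lambda_N$ of $b^N$ sites, divided into nested blocks of $b^k$ sites,
$1\le k\le N$. The hierarchical distance is $d_h(\bx,\by)=L^k$, where $k\ge1$
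is the first level at which $\bx$ and $\by$ share a block. A neutral
configuration $q\in\Z^{\Lambda_N}$ has weight
$e^{-\beta E(q)}\prod_{\bx}\lambda(q_\bx)$, where $\lambda$ is the charge
activity and
\begin{equation}\label{energy}
\beta E(q)=-\frac{\beta}{4\pi}\sum_{\bx,\by}q_\bx q_\by\ln d_h(\bx,\by)
=\tau\sum_{\text{blocks }B}\Big(\sum_{\bx\in B}q_\bx\Big)^2 .
\end{equation}
Let $f_0(x)=\sum_q\lambda(q)e^{iqx}$. Using the last expression for the energy,
one sees by induction that the $p$--th Fourier coefficient of $T^kf_0$ is the
total weight of the configurations of charge $p$ in a block of level $k$. The
partition function of the neutral gas is therefore $\Xi_N=\av{T^Nf_0}$.

From here until Section \ref{gas}, $b>1$ is any real number. Let $X=C(\T)/\R$
with the quotient of the supremum norm, and let $X_{\rm e}$ be the subspace of
even functions. The following properties are read off from (\ref{R}).
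\begin{enumerate}
\item For each $k$, the map $(\beta,u)\mapsto Ru$ is real analytic from
$(0,\infty)\times X$ to $C^k(\T)/\R$. The set $R(X)$ is bounded in
$C^k(\T)/\R$, locally uniformly in $\beta$, because $e^{-Ru}$ is a multiple of
the image under $G$ of a probability density.
\item The derivative
\begin{equation}\label{DR}
DR(u)h=b\,G(e^{-bu}h)/G(e^{-bu})
\end{equation}
is compact and has dense range in $X$. The same holds in $X_{\rm e}$ if $u$ is
even. The eigenvalues of $DR(0)$ are $L^{2-j^2\beta/4\pi}$, $j\ge1$, with
eigenfunctions $\cos jx$ and $\sin jx$.
\item $R$ commutes with translations and reflections, and
\begin{equation}\label{scale}
R_\beta[u(j\,\cdot)]=(R_{j^2\beta}u)(j\,\cdot),\qquad j=1,2,\dots
\end{equation}
\end{enumerate}

\section{Liapunov Function, Zeros and Invariant Cones}\label{tools}

We begin by showing that orbits accumulate only at fixed points. Functions of
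variable sign are included for use in Section \ref{gas}.

\begin{lemma}\label{liapunov}
Let $f_0\in C(\T)$ be real with $\|f_0\|_{b+1}=1$. Assume that $f_0>0$ or that
$b$ is an odd integer. Put $\eta_n=\|Tf_n\|_{b+1}$ and $f_{n+1}=Tf_n/\eta_n$.
Then $\{f_n\}$ is relatively compact in $C(\T)$,
$\|f_{n+1}-f_n\|_\infty\to0$, $\eta_n\to\eta>0$, and every limit point
satisfies $Tf=\eta f$.

In particular, for each $u\in X$ the set $\omega(u)$ of limit points of
$\{R^nu\}$ is a nonempty compact connected set of fixed points.
\end{lemma}

\begin{proof}
Consider the inner product $Q(F,H)=\av{F\,GH}$. Let $F_n=f_n^b$ and
$Q_n=Q(F_n,F_n)$. Then $Q(F_{n+1},F_n)=\eta_n$, and H\"older's inequality gives
$Q_n=\eta_n\av{f_n^bf_{n+1}}\le\eta_n$. Hence
\[
0\le Q(F_{n+1}-F_n,F_{n+1}-F_n)=Q_{n+1}+Q_n-2\eta_n\le Q_{n+1}-Q_n .
\]
Since $\|F_n\|_1\le1$, the increasing sequence $Q_n$ is bounded. It has a limit
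$\eta>0$, and $\eta_n\to\eta$. It follows that $f_{n+1}=GF_n/\eta_n$ is bounded
in $C^1$. If $(f_n,f_{n+1})\to(f,g)$ along a subsequence, then
$Q(g^b-f^b,g^b-f^b)=0$. Thus $g=f$ and $Tf=\eta f$.

If $f_0>0$, the limit points are nonnegative, hence strictly positive by
$Tf=\eta f$, and we may take logarithms. The limit set of a relatively compact
sequence whose steps tend to zero is connected.
\end{proof}

For real $h\in C(\T)$, let $S(h)$ be the number of sign changes around the
circle. If $h$ is analytic and not identically zero, let $Z(h)$ be the number
of its zeros, counted with multiplicity. Then $S(h)\le Z(h)<\infty$, with
equality exactly when all zeros are simple. We use the classical theorem of
Sturm and P\'olya that $S(e^{t\partial_x^2}h)\le S(h)$ for $t>0$ \cite{Po}, in
the following known sharper form (compare \cite{An}).

\begin{lemma}\label{sturm}
If $h\in C(\T)$ is real and not identically zero, then $Z(Gh)\le S(h)$.
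\end{lemma}

\begin{proof}
Let $h_t=e^{t\partial_x^2}h$, and let $x_0$ be a zero of $h_\tau$ of order $m$.
By Taylor's formula and the heat equation,
$\varepsilon^{-m}h_{\tau-\varepsilon^2}(x_0+\varepsilon y)$ tends, as
$\varepsilon\downarrow0$, to a nonzero multiple of $e^{-\partial_y^2}y^m$. This
Hermite polynomial has $m$ simple real zeros. So for small $\varepsilon$ we
have $Z(h_\tau)\le S(h_{\tau-\varepsilon^2})\le S(h)$.
\end{proof}

Every $u\in X_{\rm e}$ can be written as $u(x)=v(\cos x)$ with $v\in C[-1,1]$.
Define the closed cones
\[
\M=\{u: v\text{ is nonincreasing}\},\qquad
\C=\{u\in\M: v\text{ is convex}\},
\]
and write $u\preceq w$ if $w-u\in\M$. Note that $u\preceq w\preceq\tilde u$
implies $\|w-u\|\le\|\tilde u-u\|$.

\begin{proposition}\label{cones}
The map $R$ preserves the order $\preceq$ on $X_{\rm e}$, and it maps each of
$\M$ and $\C$ into itself. If $u\in\M\setminus\{0\}$, then $(R^2u)'/\sin x$
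extends to a strictly positive continuous function on $\T$.
\end{proposition}

\begin{proof}
Bernstein approximation is linear and preserves monotonicity and convexity. For
the first sentence we may therefore assume that the data are polynomials in
$\cos x$. The function $U=-\ln(e^{t\partial_x^2}e^{-bu})$ is then smooth for
$t\ge0$, and it solves $U_t=U_{xx}-U_x^2$ with $U(0)=bu$ and $U(\tau)=Ru$.

Let $W$ be associated in the same way with $w\succeq u$. Then $y=W_x-U_x$ solves
$y_t=y_{xx}-((U_x+W_x)y)_x$ on $(0,\pi)$, vanishes at both ends, and is
nonnegative at $t=0$. By the maximum principle, $Rw\succeq Ru$. Since $R0=0$,
the cone $\M$ is invariant.

Now let $u\in\C$, and write $U=v(t,c)$ with $c=\cos x$. The cosine coefficients
of $U$ decay rapidly, so $v$ is smooth on $[0,\tau]\times[-1,1]$. It solves
$v_t=(1-c^2)(v_{cc}-v_c^2)-cv_c$. Differentiating twice, we find for $y=v_{cc}$
\begin{equation}\label{convex}
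y_t=(1-c^2)y_{cc}-\big(5c+2(1-c^2)v_c\big)y_c+Ky+2v_c^2,
\end{equation}
where $K=8cv_c-4-2(1-c^2)y$ is bounded. Take $K_0>\sup K$, and suppose that
$e^{-K_0t}y$ has a negative minimum. This must occur at some $t>0$, and there
$y_t\le K_0y$. The first two terms on the right of (\ref{convex}) have a
nonnegative sum at that point. This is clear if $|c|<1$, and at $c=\pm1$ the sum
is $\mp5y_c\ge0$. Thus $y_t\ge Ky>K_0y$, a contradiction. Hence $Ru\in\C$.

Finally, let $u\in\M\setminus\{0\}$. Then $w=Ru\in\M$ is smooth, and it is
nonconstant because $G$ is injective. So $S((e^{-bw})')=2$. By Lemma
\ref{sturm}, the only zeros of $(e^{-Rw})'=G(e^{-bw})'$ are $0$ and $\pi$, and
both are simple.
\end{proof}

\section{Fixed Points}\label{fixed}

In this section we find all fixed points and the spectrum of the linearization
at each of them.

\begin{theorem}\label{classification}
Let $L>1$ and $\beta>0$.
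\begin{enumerate}
\item[(a)] For each integer $j\ge1$ with $\beta<8\pi/j^2$, there is a unique
even fixed point $\phi_j\in X$ that has period $2\pi/j$ and is strictly
increasing on $[0,\pi/j]$. Every nonzero fixed point in $X$ is a translate of
one of these.
\item[(b)] $\phi_j$ is real analytic in $\beta\in(0,8\pi/j^2)$ and tends to $0$
as $\beta\uparrow8\pi/j^2$.
\item[(c)] $DR(\phi_j)$ has exactly $2j-2$ eigenvalues larger than $1$, counted
with multiplicity, and $j-1$ of them belong to $X_{\rm e}$. The eigenvalue $1$
is simple, with eigenfunction $\phi_j'$. The rest of the spectrum lies in
$[0,1)$.
\item[(d)] If $\beta<8\pi$, then $R^nu\to\phi_1$ for every
$u\in\M\setminus\{0\}$.
\end{enumerate}
\end{theorem}

We first study a family of linear operators. For real even $V\in C(\T)$, let
\[
A_Vh=G(e^{-V}h).
\]
This operator is compact, self--adjoint and positive definite on
$L^2(e^{-V}dx)$. It is unitarily equivalent to $B_V=e^{-V/2}Ge^{-V/2}$ on
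$L^2(dx)$. Denote its eigenvalues by $\mu_0\ge\mu_1\ge\dots>0$.

\begin{lemma}[Oscillation]\label{osc}
We have $\mu_0>\mu_1\ge\mu_2>\mu_3\ge\mu_4>\cdots$. The eigenfunction of
$\mu_0$ is even and has no zeros. For $k\ge1$, the real spectral subspace
$\E_k$ of $\{\mu_{2k-1},\mu_{2k}\}$ is spanned by an even and an odd
eigenfunction. Every nonzero element of $\E_k$ has exactly $2k$ zeros, all
simple.
\end{lemma}

\begin{proof}
By Lemma \ref{sturm}, $Z(A_Vh)\le S(h)$. Hence every real eigenfunction has only
simple zeros, and their number is unchanged by small $C^1$ perturbations. By
connectedness, this number is the same for all eigenfunctions of a given
eigenvalue.

Replace $V$ by $sV$, $0\le s\le1$, and let $n_i(s)$ be the number of zeros
belonging to $\mu_i(s)$. The eigenvalues are continuous in $s$. If $s_l\to s$,
the eigenvalue equation shows that normalized eigenfunctions of $\mu_i(s_l)$
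converge in $C^1$, along a subsequence, to an eigenfunction of $\mu_i(s)$. So
$n_i$ is constant. Its values at $s=0$ are $n_0=0$ and $n_{2k-1}=n_{2k}=2k$.
This gives the strict inequalities for every $s$, and the claim about $\mu_0$.
The spectral projection onto $\E_k$ is then continuous in $s$. The trace of the
reflection $x\mapsto-x$ on $\E_k$ is an integer, so it keeps the value $0$ that
it has at $s=0$.

Finally, let $h\in\E_k\setminus\{0\}$. After normalization, both $A_V^nh$ and
$A_V^{-n}h$ converge in $\E_k$ to eigenfunctions. For large $n$ it follows that
\[
2k=Z(A_V^nh)\le S(h)\le Z(h)\le S(A_V^{-n}h)=2k,
\]
which proves the last claim.
\end{proof}

Let $h_{\rm o}$ and $h_{\rm e}$ be the odd and even eigenfunctions in $\E_1$,
normalized in $L^2(e^{-V}dx)$, and let $\mu_{\rm o}(V)$ and $\mu_{\rm e}(V)$ be
their eigenvalues. Lemma \ref{osc} does not say which is larger. Stability
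depends on exactly this point.

\begin{proposition}\label{order}
Let $V(x)=v(\cos x)$, where $v\in C^1[-1,1]$ is convex and $v'<0$ on $[-1,1]$.
Then $\mu_{\rm o}(V)>\mu_{\rm e}(V)$.
\end{proposition}

\begin{proof}
We treat affine $v$ first and then deform the general case to it.

\step{Part I: $V=-a\cos x$ with $a>0$.}
Let $B_V\otimes B_V$ act on the antisymmetric functions in $L^2(\T^2)$. Its
eigenvalues are $\mu_i\mu_k$, $i<k$. Use the basis
$\mathbf e_p\wedge\mathbf e_q$, $p<q$, where $\mathbf e_p=e^{ipx}$. In this
basis, multiplication by $2\cos x_1+2\cos x_2$ is the adjacency matrix of the
nearest--neighbor graph on $\{(p,q)\in\Z^2:p<q\}$. The graph is connected, so
multiplication by $e^{a(\cos x_1+\cos x_2)/2}$ has strictly positive matrix
entries. The matrix of $G\otimes G$ is diagonal with positive diagonal. Hence
all entries of $B_V\otimes B_V$ are strictly positive.

By the Perron--Frobenius theorem, the top eigenvalue $\mu_0\mu_1$ is simple, so
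$\mu_1>\mu_2$. Moreover, if $\psi_0,\psi_1$ are the first two eigenfunctions of
$B_V$, some multiple of $\psi_0\wedge\psi_1$ has positive coordinates. The
reflection $(x_1,x_2)\mapsto(-x_1,-x_2)$ sends $\mathbf e_p\wedge\mathbf e_q$ to
$-\mathbf e_{-q}\wedge\mathbf e_{-p}$, so it cannot fix that vector. Since
$\psi_0$ is even, $\psi_1$ is odd.

\step{Part II: The general case.}
For $(s,a)\in\R^2$ put
\[
V_{s,a}=sV-a\cos x,\qquad
\gamma(s,a)=\ln\mu_{\rm o}(V_{s,a})-\ln\mu_{\rm e}(V_{s,a}).
\]
Each of the two eigenvalues is simple within its parity class. So $\gamma$ is
smooth, and locally $h_{\rm o},h_{\rm e}$ can be chosen to depend continuously
on $(s,a)$ in $C^1$. First order perturbation theory for $B_{V_{s,a}}$ gives
\begin{equation}\label{FH}
\partial_s\gamma=\int_\T V\rho\,dx,\qquad
\partial_a\gamma=-\int_\T\rho\cos x\,dx,\qquad
\rho=(h_{\rm e}^2-h_{\rm o}^2)\,e^{-V_{s,a}} .
\end{equation}

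The function $\rho$ is even and has integral zero. At $0$ and $\pi$ we have
$h_{\rm o}=h_{\rm e}'=0$, and the zeros of $h_{\rm e}$ are simple, so $\rho>0$
there. Also $h_{\rm e}^2-h_{\rm o}^2=h(x)h(-x)$ with $h=h_{\rm e}+h_{\rm o}$,
and $h$ has exactly two zeros on $\T$ by Lemma \ref{osc}. Thus $\rho$ has at
most two zeros in $(0,\pi)$. It must take negative values, so it has exactly two
zeros $x_1<x_2$ there. It is negative between them and positive on the rest of
$[0,\pi]$. Since the zeros of $h$ are simple, $x_1$ and $x_2$ are continuous in
$(s,a)$.

Let $c\mapsto m_0-mc$ be the affine function that agrees with $v$ at $\cos x_1$
and $\cos x_2$. Then $m=m(s,a)$ is continuous, and
$0<\min|v'|\le m\le\max|v'|$. By convexity, $(V-m_0+m\cos x)\rho\ge0$
everywhere. Integrating and using (\ref{FH}), we obtain
\[
\partial_s\gamma-m\,\partial_a\gamma\ge0 .
\]
By Peano's theorem, the problem $a'(s)=-m(s,a(s))$, $a(1)=0$, has a solution on
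$[0,1]$. It satisfies $a(0)>0$, and $\gamma(s,a(s))$ is nondecreasing.
Therefore $\gamma(1,0)\ge\gamma(0,a(0))$, which is positive by Part I.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
Let $\phi$ be a fixed point. Since $b\neq1$, we can choose its additive constant
so that $f=e^{-\phi}$ satisfies $Tf=f$. If $\phi$ is even, put $V=(b-1)\phi$.
Then
\begin{equation}\label{conj}
DR(\phi)h=b\,f^{-1}A_V(fh),\qquad A_Vf=f,\qquad A_Vf'=f'/b .
\end{equation}
Thus $\mu_0=1$, and the nonzero spectrum of $DR(\phi)$ on $X$ consists of the
numbers $b\mu_i$, $i\ge1$. The proof has five parts.

\step{Part I: Nonzero fixed points in $\C$ attract.}
Let $\phi\in\C\setminus\{0\}$ be fixed. By Proposition \ref{cones},
$\phi'/\sin x$ is continuous and strictly positive. So Proposition \ref{order}
applies to $V$. Also $f'$ has two zeros, so it belongs to $\E_1$. Hence
\begin{equation}\label{gap}
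b\mu_{\rm e}<b\mu_{\rm o}=1 .
\end{equation}
The spectral radius of $DR(\phi)$ on $X_{\rm e}$ is $b\mu_{\rm e}$. Therefore
$\phi$ attracts a neighborhood of itself in $X_{\rm e}$, and its basin in
$X_{\rm e}$ is open.

\step{Part II: The cone $\M$ for $\beta<8\pi$.}
Let $w_a=-a\cos x$, which lies in $\C$ for $a\ge0$. In $C^2(\T)/\R$ we have
\[
Rw_\varepsilon-w_\varepsilon=(be^{-\tau}-1)w_\varepsilon+O(\varepsilon^2),
\qquad be^{-\tau}>1 .
\]
An even function $r\in C^2(\T)$ satisfies
$|r'|\le\frac\pi2\|r''\|_\infty|\sin x|$. So
$Rw_\varepsilon\succeq w_\varepsilon$ for all small $\varepsilon>0$.

Given $a>0$, take such an $\varepsilon\le a$. By Proposition \ref{cones},
$R^nw_a\in\C$ and $R^nw_a\succeq w_\varepsilon$ for all $n$. By Lemma
\ref{liapunov}, $\omega(w_a)$ consists of nonzero fixed points in $\C$. Part I
shows that $R^nw_a$ converges and that its limit is locally constant in $a$.
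The limit is thus the same for all $a>0$. Call it $\phi_1$.

If $u\in\M\setminus\{0\}$, Proposition \ref{cones} gives $a,a'>0$ with
$w_a\preceq R^2u\preceq w_{a'}$. Applying $R^n$ proves (d). In particular,
$\phi_1$ is the only nonzero fixed point in $\M$.

\step{Part III: The cone $\M$ for $\beta\ge8\pi$, and dependence on $\beta$.}
If $\beta>8\pi$, then $0$ also attracts. So $\lim R^nw_a$ exists and is locally
constant on $a\ge0$, and it must be $0$. By comparison, every orbit in $\M$
tends to $0$.

At any $\beta$, a nonzero fixed point in $\C$ continues to an analytic branch of
even fixed points for nearby $\beta$, by (\ref{gap}) and the implicit function
theorem. The branch is continuous in $C^2$. It therefore keeps the property
$\phi'/\sin x>0$ and stays in $\M\setminus\{0\}$. For $\beta<8\pi$ this shows
that $\phi_1$ is analytic in $\beta$. At $\beta=8\pi$ such a branch would
contradict the preceding paragraph. So at $8\pi$ we again have
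$\omega(w_a)=\{0\}$, and every orbit in $\M$ tends to $0$.

As $\beta\uparrow8\pi$, the functions $\phi_1$ stay in a compact set, and their
limit points are fixed points in $\M$ at $8\pi$. Hence $\phi_1\to0$.

\step{Part IV: All fixed points.}
Define $\phi_j(x;\beta)=\phi_1(jx;j^2\beta)$ for $\beta<8\pi/j^2$. By
(\ref{scale}) it is a fixed point.

Conversely, let $f=e^{-\phi}$ be any nonconstant solution of $Tf=f$, and suppose
that $f'(a)=0$. The function $h(x)=f(a+x)-f(a-x)$ is the image under $G$ of
$f^b(a+x)-f^b(a-x)$, which has the same sign as $h$ at each point. If
$h\not\equiv0$, Lemma \ref{sturm} gives $Z(h)\le S(h)$, so all zeros of $h$ are
simple. But $h(0)=h'(0)=0$. Hence $f$ is symmetric about each of its critical
points.

These points are finite in number, since $f$ is analytic. Translate a minimum of
$\phi$ to $0$, and let $l>0$ be the next critical point. Then $\phi$ increases
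strictly on $[0,l]$ and is symmetric about $0$ and $l$. Its least period is
$2l$, so $l=\pi/j$ for an integer $j$. By (\ref{scale}), $\phi(\cdot/j)$ is a
nonzero fixed point in $\M$ at $j^2\beta$. Parts II and III give
$j^2\beta<8\pi$ and $\phi=\phi_j$. This proves (a) and (b).

\step{Part V: The spectrum.}
For $\phi=\phi_j$, the eigenfunction $f'$ has $2j$ zeros, so it lies in $\E_j$.
Let $h_{\rm e}$ be the even eigenfunction in $\E_1$ for $\phi_1$ at $j^2\beta$.
Then $h_{\rm e}(jx)$ is an eigenfunction for $\phi_j$ with $2j$ zeros. Its
eigenvalue is less than $1/b$ by (\ref{gap}). Hence
$\mu_{2j-2}>\mu_{2j-1}=1/b>\mu_{2j}$, and (c) follows from Lemma \ref{osc}.
\end{proof}

\section{Stability}\label{stability}

Let $\Gamma_j\subset X$ be the circle of translates of $\phi_j$.

\begin{theorem}[Global Stability]\label{global}
Let $L>1$ and $\beta>0$. For every $u\in X$, the sequence $R^nu$ converges to a
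fixed point, together with all its derivatives. The convergence is exponentially
fast, except possibly when the limit is $0$ and $\beta=8\pi/j^2$ for an integer
$j$.

If $\beta\ge8\pi$, the limit is $0$. If $\beta<8\pi$, the set of $u$ whose limit
lies in $\Gamma_1$ is open and dense in $X$, and its intersection with
$X_{\rm e}$ is open and dense in $X_{\rm e}$.
\end{theorem}

We need a standard cone estimate.

\begin{lemma}\label{saddle}
Let $\Phi$ be a $C^1$ map near the origin of a Banach space, with $\Phi(0)=0$.
Suppose that $D=D\Phi(0)$ is compact with spectrum in $[0,\infty)$. Write
$h=h^++h^-$ according to the spectrum in $(1,\infty)$ and in $[0,1]$. There are
an equivalent norm and a closed ball $U$ about $0$ such that the difference
$\delta_n$ of any two orbits that stay in $U$ satisfies
$\|\delta_n^+\|\le\|\delta_n^-\|$ for all $n$. If $1$ is not an eigenvalue, then
$\delta_n\to0$ exponentially.
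\end{lemma}

\begin{proof}
Choose a norm with $\|h\|=\max(\|h^+\|,\|h^-\|)$, $\|Dh^+\|\ge r_+\|h^+\|$ and
$\|Dh^-\|\le r_-\|h^-\|$, where $r_+>\max(1,r_-)$. If $1$ is not an eigenvalue,
we can take $r_-<1$. Choose $U$ so that $\Phi-D$ has Lipschitz constant
$\varepsilon$ on $U$, with $r_+-\varepsilon>\max(1,r_-+\varepsilon)$.

If $\|\delta_n^+\|>\|\delta_n^-\|$ for some $n$, this inequality persists, and
$\|\delta_n^+\|$ grows at least by the factor $r_+-\varepsilon$ at each step.
That is impossible in $U$. It follows also that
$\|\delta_{n+1}\|=\|\delta_{n+1}^-\|\le(r_-+\varepsilon)\|\delta_n\|$, which
gives the last claim for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
It suffices to prove convergence in $X$, because $R$ is locally Lipschitz from
$X$ to $C^k(\T)/\R$.

\step{Part I: Convergence.}
Let $u_n=R^nu$. By Lemma \ref{liapunov} and Theorem \ref{classification}, either
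$u_n\to0$ or $\operatorname{dist}(u_n,\Gamma_j)\to0$ for some $j$. In the first
case the rate follows from Lemma \ref{saddle}. In the second case put
$\phi=\phi_j$, $f=e^{-\phi}$ and
\[
\ell(h)=\av{h\,\phi'f^{b+1}}\big/\av{(\phi')^2f^{b+1}},\qquad Y=\ker\ell\subset X .
\]
The operator $DR(\phi)$ is symmetric for the weight $f^{b+1}$. So $Y$ is
invariant under it, and $1$ is not an eigenvalue on $Y$.

The function $(a,w)\mapsto\ell(w(\cdot+a)-\phi)$ is smooth on $\R\times X$,
since the translation can be moved onto the weight. For $w$ near $\phi$ it has a
unique small zero $a=a(w)$, which is smooth in $w$, with $Da(\phi)=-\ell$. For
small $h\in Y$ define
\[
\Phi(h)=w(\cdot+a(w))-\phi,\qquad w=R(\phi+h).
\]
This is a $C^1$ map into $Y$, because $R$ is smooth into $C^2(\T)/\R$. Its
derivative at $0$ is $DR(\phi)|_Y$.

For a large $n_0$, choose $a_{n_0}$ so that
$h_{n_0}=u_{n_0}(\cdot+a_{n_0})-\phi$ is a small element of $Y$. As long as
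$h_n$ is small, set $h_{n+1}=\Phi(h_n)$ and $a_{n+1}=a_n+a(R(\phi+h_n))$. Then
$u_n(\cdot+a_n)=\phi+h_n$. Since $\Gamma_j$ is transversal to $\phi+Y$, we have
$\|h\|\le C\operatorname{dist}(\phi+h,\Gamma_j)$ for small $h\in Y$. By
induction, $h_n$ stays in the ball of Lemma \ref{saddle} if $n_0$ is large
enough. So $h_n\to0$ exponentially. As $|a_{n+1}-a_n|\le C\|h_n\|$, the sequence
$u_n$ converges exponentially to a point of $\Gamma_j$.

\step{Part II: The generic limit.}
Let $\beta<8\pi$. For $j=1$ the spectral radius of $D\Phi(0)$ is less than $1$.
Thus $\Gamma_1$ attracts a neighborhood of itself, and its basin is open.

The other fixed points form a compact set, and at each of them $DR$ has an
eigenvalue larger than $1$. Apply Lemma \ref{saddle} to $R$ at these points, and
cover the set by the interiors of finitely many of the balls $U$. By Part I,
every $u$ outside the basin of $\Gamma_1$ lies in one of the countably many
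closed sets
\[
\{u: R^nu\in U\text{ for all }n\ge n_0\}.
\]
Suppose that one of these has an interior point $u$. Compare the orbits of $u$
and $u+th$, and let $t\to0$. We find that the range of $DR^{n_0}(u)$ lies in the
closed proper subset $\{\|\delta^+\|\le\|\delta^-\|\}$ of $X$. But this range is
dense. So all these sets are nowhere dense, and the basin is dense by Baire's
theorem.

The same proof works in $X_{\rm e}$. The even fixed points outside $\Gamma_1$
are $0$, $\phi_j$ and $\phi_j(\cdot+\pi/j)$ with $j\ge2$, and by Lemma \ref{osc}
each has an even unstable direction.
\end{proof}

The argument also removes the parity and cone conditions of \cite{GM} in the
limit $L\downarrow1$. We record this for completeness. For parabolic equations
of this kind, convergence of bounded orbits is already known \cite{CM}.

\begin{proposition}\label{limit}
Theorem \ref{global} holds for the solutions of (\ref{pde}), taken modulo
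constants, with arbitrary continuous periodic initial data.
\end{proposition}

\begin{proof}
The function $f=e^{-u}$ solves $f_t=\alpha f_{xx}+2f\ln f$. By comparison with
solutions independent of $x$, it exists and is positive for all time. The
time--one map is smooth from $X$ to each $C^k(\T)/\R$. Its derivative has dense
range, by backward uniqueness for the adjoint linear equation
\cite[Section 7.3]{H}.

Next, $w=u_{xx}$ solves $w_t=\alpha(w_{xx}-2u_xw_x)+2w(1-\alpha w)$. The maximum
principle gives $\alpha w\le(1-e^{-2t})^{-1}$. By periodicity this bounds $u_x$
for $t\ge1$, and parabolic regularity then bounds the higher derivatives for
$t\ge2$. For $g=f/\|f\|_2$ one computes
\[
\frac d{dt}\av{\tfrac\alpha2g_x^2-g^2\ln g}=-\av{g_t^2}.
\]
By LaSalle's principle, each limit set is a connected set of equilibria.

An equilibrium solves a reversible second order ordinary differential equation,
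so it is even about each critical point. By \cite[Theorem 4.1]{GM}, the even
equilibria are as in Theorem \ref{classification}(a). By
\cite[Theorem 5.3]{GM}, the linearized generator at $\phi_1$ has strictly
negative spectrum on $X_{\rm e}$. Lemma \ref{osc} has its classical counterpart
for periodic Sturm--Liouville problems \cite[Chapter 8]{CL}. So Part V of the
proof of Theorem \ref{classification} yields (c) for the time--one map. The
proof of Theorem \ref{global} now applies to that map, with the weight $f^2$ in
the definition of $\ell$.
\end{proof}

\begin{remark}\rm
Even in the cone $u\ge u(0)=0$, $\alpha u_{xx}<1$, one cannot replace $\Gamma_1$
by the single point $\phi_1$, as the statement of \cite[Theorem 5.14]{GM} does.
For small $\varepsilon>0$ the function $\varepsilon(1+\cos x)\sin^2x$ lies in
that cone, and its $\cos x$ coefficient is positive. This mode dominates the
linearized flow at a large fixed time. If $\varepsilon$ is small enough, the
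solution of (\ref{pde}) satisfies $u_x/\sin x<0$ at that time, and so do the
solutions with nearby even data. By the maximum principle they remain
nonincreasing on $[0,\pi]$, so they do not tend to $\phi_1$. For the gas, it is
the positivity of the activities that selects $\phi_1$.
\end{remark}

\section{Absence of an Intermediate Phase}\label{gas}

In this section $b\ge2$ is an integer, and the activity satisfies
\begin{equation}\label{A}
\lambda\in\ell^1(\Z),\quad \lambda(q)=\lambda(-q)\ge0,\quad \lambda(0)>0,\quad
\operatorname{supp}\lambda\text{ generates }\Z .
\end{equation}
The last condition only fixes the unit of charge. If the support generates
$d\Z$ with $d\ge2$, one replaces $\beta$ by $d^2\beta$. Examples are the
standard gas $\lambda(q)=I_q(2z)$ and the hard--core gas
$\lambda=\delta_0+z(\delta_1+\delta_{-1})$, for any $z>0$, and the Villain gas
$\lambda(q)=e^{-cq^2}$, $c>0$, which is dual to the integer--valued Gaussian
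field. The function $f_0=\sum_q\lambda(q)e^{iqx}$ may change sign.

We first show that no such gas lies in the exceptional set of Theorem
\ref{global}.

\begin{theorem}\label{universal}
Assume (\ref{A}). Then $T^nf_0>0$ for all large $n$. In $X$, the sequence
$-\ln T^nf_0$ tends to $\phi_1$ if $\beta<8\pi$ and to $0$ if $\beta\ge8\pi$.
The convergence is exponentially fast if $\beta\ne8\pi$.
\end{theorem}

\begin{proof}
The Fourier coefficients of $T^nf_0$ are nonnegative. Their support is the
$b^n$--fold sumset of $\operatorname{supp}\lambda$, which increases to $\Z$.

\step{Part I: Positivity.}
If $b$ is even, then $Tf_0>0$. Let $b$ be odd, normalize the iterates $f_n$ as in
Lemma \ref{liapunov}, and suppose that none is strictly positive. Each limit
point $f$ has $f(0)=\|f\|_\infty>0$. It must also take negative values, since
otherwise $f=Tf/\eta>0$ and some $f_n$ would be positive. By compactness, the
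positive and negative parts of $f_n^b$ have integrals bounded below for large
$n$. Since $G|F|-|GF|=2\min(GF_+,GF_-)$ and $\|f_{n+1}-f_n\|_\infty\to0$, there
are $\delta,\delta'>0$ such that, for large $n$,
\begin{equation}\label{gain}
\eta_n^{-1}G(|f_n|^b)\ge|f_{n+1}|+\delta'\ge(1+\delta)|f_n| .
\end{equation}

Let $g_0$ be the constant $\av{f_0}>0$, and put
$g_{n+1}=\eta_n^{-1}G(f_n^{b-1}g_n)$. By induction $f_n-g_n$ has nonnegative
Fourier coefficients, so $\av{g_n}\le\av{f_n}\le1$. Since $b-1$ is even,
$g_n>0$, and $\max g_n/\min g_n$ is bounded by the same ratio for the kernel of
$G$. Hence $y_n=\av{|f_n|^bg_n}$ is comparable to $\av{g_n}$, and in particular
it is bounded. But (\ref{gain}) and the symmetry of $G$ give
\[
(1+o(1))\,y_{n+1}=\av{|f_n|^bg_{n+1}}\ge(1+\delta)\,y_n ,
\]
a contradiction. So some iterate is positive, and then all later ones are.

\step{Part II: The limit.}
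By Theorem \ref{global}, $-\ln T^nf_0$ tends to a fixed point $\phi$, at the
stated rate once $\phi$ is identified. Let $f=e^{-\phi}$ with $Tf=f$. From now
on $f_n$ denotes the multiple of the $n$--th iterate with $\av{f_n}=\av f$. Then
\begin{equation}\label{cn}
f_n\to f,\qquad f_{n+1}=c_nTf_n,\qquad c_n=\av{f^b}/\av{f_n^b}\to1 .
\end{equation}
As $\hat f\ge0$, the function $f$ is maximal at $0$. So $\phi=\phi_j$ for some
$j\ge0$, where $\phi_0=0$. Suppose that $\beta<8\pi$ and $j\neq1$.

For real $\xi$ define the symmetric matrix
\begin{equation}\label{M}
M^\xi(p,q)=e^{-\tau(p+\xi)^2/2}\;\widehat{f^{b-1}}(p-q)\;e^{-\tau(q+\xi)^2/2},
\qquad p,q\in\Z .
\end{equation}
Its entries are nonnegative, and it defines a compact positive operator on
$\ell^2(\Z)$. The matrix $M^0$ represents $G^{1/2}f^{b-1}G^{1/2}$, so it has the
eigenvalues of the operator $A_V$ in (\ref{conj}). At least three of them exceed
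$1/b$.

Now $M^0$ does not couple $j\Z$ to its complement, and its block on $j\Z$ has
only one eigenvalue above $1/b$. This is trivial for $j=0$. For $j\ge2$ it is
Theorem \ref{classification}(c) for $\phi_1$ at $j^2\beta$. Hence there is a
finite set $I$, disjoint from $j\Z$, such that the submatrix of $M^0$ on $I$ has
top eigenvalue $r>1/b$. Let $\chi\ge0$ be a corresponding eigenvector.

Let $k_n$ be the part of $f_n$ with frequencies in $j\Z$, so that $k_n\to f$.
Expand $(k_n+(f_n-k_n))^b$ and keep only the term linear in $f_n-k_n$. For
$p\in I$ this gives
\[
\hat f_{n+1}(p)\ge c_n\,b\,e^{-\tau p^2}\sum_{q\in I}
\widehat{k_n^{b-1}}(p-q)\,\hat f_n(q).
\]
Thus $y_n=\sum_{q\in I}\chi(q)e^{\tau q^2/2}\hat f_n(q)$ satisfies
$y_{n+1}\ge(br-o(1))y_n$. It is positive for large $n$, and it tends to $0$.
This contradiction shows that $j=1$.
\end{proof}

We turn to the thermodynamic consequences. Let $\mathbb E_N$ denote expectation
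in the neutral gas on $\Lambda_N$. For $0<\xi<1/2$, the correlation of two
external fractional charges $\pm\xi$ is
\[
C_N^\xi(\bx,\by)=\mathbb E_N\,
e^{-\beta\left[E(q+\xi\delta_\bx-\xi\delta_\by)-E(q)\right]} .
\]
In (b) and (c) below, the limit is taken as $d_h=d_h(\bx,\by)\to\infty$ and
$L^N/d_h\to\infty$.

\begin{theorem}\label{phase}
Assume (\ref{A}).
\begin{enumerate}
\item[(a)] The pressure $P(\beta)=\lim_Nb^{-N}\ln\Xi_N$ is real analytic on
$(0,8\pi)$ and on $(8\pi,\infty)$.
\item[(b)] For $\beta\neq8\pi$ and $0<\xi<1/2$, the product
$d_h^{\,\kappa}\,C_N^\xi(\bx,\by)$ has a finite positive limit, where
$\kappa=\kappa(\xi,\beta)$ does not depend on $\lambda$. For $\beta>8\pi$,
$\kappa=\beta\xi^2/2\pi$. For $0<\beta<8\pi$, $\kappa$ is real analytic in
$(\xi,\beta)$ and
\[
0<\kappa<\beta\xi^2/2\pi .
\]
In particular, $8\pi$ is the only singular point of $\kappa(\xi,\cdot)$.
\item[(c)] For $0<\beta<8\pi$,
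\[
d_h^{\,4}\;\mathbb E_N(q_\bx q_\by)\longrightarrow
-L^4\,\av{(\phi_1')^2e^{-(b+1)\phi_1}}\big/\av{e^{-(b+1)\phi_1}}<0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We keep the notation (\ref{cn}) and (\ref{M}).

\step{Part I: The pressure.}
Let $\bar Tg=Tg/\av{g^b}$ and $\bar f_n=\bar T^n(f_0/\av{f_0})$. Then
$\Xi_{n+1}=\Xi_n^b\av{\bar f_n^{\,b}}$ with $\Xi_0=\lambda(0)$, so
\begin{equation}\label{series}
P(\beta)=\ln\lambda(0)+\sum_{n\ge0}b^{-n-1}\ln\av{\bar f_n^{\,b}} .
\end{equation}
Fix $\beta_0\neq8\pi$, and let $\bar f=\lim\bar f_n$ at $\beta_0$. On complex
even functions of mean one, $\bar T$ is holomorphic in $(\beta,g)$ near
$(\beta_0,\bar f)$. Its derivative in $g$ at that point is conjugate to
$DR(\phi)$ on the complexification of $X_{\rm e}$. By Theorems
\ref{classification} and \ref{universal}, the spectral radius is less than $1$.

In an adapted norm, $\bar T$ therefore maps a small ball about $\bar f$ into
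itself for all $\beta$ in a complex disc about $\beta_0$. We take the ball so
small that $\operatorname{Re}\av{g^b}\ge\frac12$ on it, which is possible since
$\av{\bar f^{\,b}}\ge1$. At $\beta_0$, some $\bar f_{n_0}$ lies in the interior
of the ball. After shrinking the disc, this holds throughout the disc, and the
first $n_0$ terms of (\ref{series}) are holomorphic there. The remaining
logarithms are holomorphic and uniformly bounded. This proves (a).

\step{Part II: A formula for correlations.}
Let $d_h=L^{m+1}$, with $m$ so large that $f_m>0$. Put
\begin{equation}\label{g}
g_0=e^{i\xi x}f_0,\qquad g_{n+1}=c_nG(f_n^{b-1}g_n),\qquad
P_nr=G(f_n^br)/G(f_n^b).
\end{equation}
Sum over the charges block by block, as in Section \ref{model}. For $n\le m$,
the blocks of level $n$ that contain $\bx$ and $\by$ contribute $g_n$ and its
complex conjugate in place of $f_n$. Their common block of level $m+1$
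contributes $c_mG(f_m^{b-2}|g_m|^2)=f_{m+1}P_m(|g_m/f_m|^2)$. Continuing up to
level $N$, we get
\begin{equation}\label{corr}
C_N^\xi=\nu_{m,N}\big(|g_m/f_m|^2\big),\qquad
\nu_{m,N}(r)=\av{f_N\,P_{N-1}\cdots P_mr}\big/\av{f_N}.
\end{equation}

The Markov operators $P_n$ converge in norm to $P_\infty r=G(f^br)/f$. This
operator has a strictly positive kernel, and its invariant probability measure
is $\nu\propto f^{b+1}dx$. Given $r\in C(\T)$, choose $l$ so that
$P_\infty^lr$ is uniformly close to the constant $\nu(r)$. The same is then true
of $P_{m+l-1}\cdots P_mr$ for large $m$, and further Markov operators preserve
this. Hence $\nu_{m,N}(r)\to\nu(r)$ as $m\to\infty$ and $N-m\to\infty$.

For $\mathbb E_N(q_\bx q_\by)$, both sites start from $g_0=-if_0'$ instead. The
recursion (\ref{g}) then gives $g_n=-ib^{-n}f_n'$. Thus
$\mathbb E_N(q_\bx q_\by)=-b^{-2m}\nu_{m,N}((f_m'/f_m)^2)$, and (c) follows.

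\step{Part III: Fractional charges.}
For $n\ge1$, write the functions in (\ref{g}) as
\[
g_n=\sum_qe^{-\tau(q+\xi)^2/2}\,y_n(q)\,e^{i(q+\xi)x}.
\]
Then $y_n\in\ell^2(\Z)$, $y_n\ge0$, $y_n(0)>0$ and $y_{n+1}=M_ny_n$. Here $M_n$
is given by (\ref{M}) with $c_nf_n^{b-1}$ in place of $f^{b-1}$. By Theorem
\ref{universal}, the numbers $\varepsilon_n=\|M_n-M^\xi\|$ are summable.

Let $\mu$ be the top eigenvalue of $M^\xi$, and let $\chi\ge0$ be a unit
eigenvector. We claim that $\mu$ is simple and that
\begin{equation}\label{overlap}
\limsup_{n\to\infty}\,(\chi,y_n)/\|y_n\|>0 .
\end{equation}
If $\beta>8\pi$, then $M^\xi$ is diagonal, $\mu=e^{-\tau\xi^2}$ is simple and
$\chi=\delta_0$. In this case (\ref{overlap}) follows from
$y_{n+1}(0)\ge(\mu-\varepsilon_n)y_n(0)$ and
$\|y_{n+1}\|\le(\mu+\varepsilon_n)\|y_n\|$.

If $\beta<8\pi$, then $\hat f\ge0$, and $\hat f(0),\hat f(\pm1)>0$ because $f$
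is positive and decreases strictly on $[0,\pi]$. Iterating $f=Tf$ shows that all
$\hat f(q)$ are positive. So all entries of $M^\xi$ are positive, $\mu$ is
simple, and $\chi>0$. If (\ref{overlap}) failed, $y_n/\|y_n\|$ would tend to $0$
in each coordinate, hence weakly. Compactness of $M^\xi$ would then give
$\|y_{n+1}\|/\|y_n\|\to0$. This is impossible, because
$y_{n+1}(0)\ge M_n(0,0)y_n(0)$ bounds $\|y_n\|$ below by a geometric sequence.
The claim is proved.

Let $\mu'<\mu$ be the second eigenvalue of $M^\xi$, and put
$t_n=\|y_n-(\chi,y_n)\chi\|/(\chi,y_n)$. Whenever the denominator on the right
is positive,
\[
\Big|\frac{(\chi,y_{n+1})}{(\chi,y_n)}-\mu\Big|\le\varepsilon_n(1+t_n),\qquad
t_{n+1}\le\frac{\mu't_n+\varepsilon_n(1+t_n)}{\mu-\varepsilon_n(1+t_n)} .
\]
By (\ref{overlap}), $t_n$ is bounded along a subsequence. The second inequality
then gives $t_n\to0$, and the first shows that $\mu^{-n}y_n$ converges to a
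positive multiple of $\chi$. So $\mu^{-n}g_n/f_n$ converges uniformly to a
continuous function $r\not\equiv0$. By (\ref{corr}),
$\mu^{-2m}C_N^\xi\to\nu(|r|^2)>0$. This is the limit in (b), with
\[
\kappa=-2\ln\mu/\ln L .
\]

\step{Part IV: The exponent for $\beta<8\pi$.}
By Theorem \ref{classification}(b), $M^\xi$ is analytic in $(\xi,\beta)$, and
hence so is its simple eigenvalue $\mu$. The function $r$ satisfies
$P_\infty r=\mu r$ on $\R$ and $r(x+2\pi)=e^{2\pi i\xi}r(x)$. It is not
constant, so $|P_\infty r|<\max|r|$ everywhere. Hence $\mu<1$.

The matrix $M^0$ has top eigenvalue $1$, with an even positive unit eigenvector
$\chi_0$. Using the symmetry $(p,q)\mapsto(-p,-q)$, we obtain
\[
\mu\ge(\chi_0,M^\xi\chi_0)
=e^{-\tau\xi^2}\sum_{p,q}\chi_0(p)M^0(p,q)\chi_0(q)\cosh\big(\tau\xi(p+q)\big)
>e^{-\tau\xi^2}.
\]
These are the two bounds on $\kappa$. An analytic continuation of
$\beta\xi^2/2\pi$ through $8\pi$ would violate the upper one.
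\end{proof}

\begin{remark}\rm
Part (b) extends \cite[Theorem 1.2]{BH}, for constant $\tau$, from $\beta$ near
$8\pi$ to all $\beta<8\pi$. The decay $d_h^{-4}$ in (c) is the one that Benfatto
and Renn \cite{BR} found at the fixed point near $8\pi$ and proposed as the
meaning of screening in the hierarchical model. We have not decided whether the
pressure itself is singular at $8\pi$.
\end{remark}

\begin{remark}\rm
The thresholds $\beta=8\pi(1-1/2n)$ of \cite{GN} are exactly the solutions of
$(be^{-\tau})^{2n}=b$. They are resonances between two eigenvalues of $T$ at the
trivial fixed point, which corresponds to zero activity. At every positive
activity the flow leaves that fixed point, by Theorem \ref{universal}, and by
Theorem \ref{phase} neither $P$ nor $\kappa$ is singular at any of these values.
\end{remark}

\end{document}
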